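# Tilting modules below the Coxeter number and an exotic symmetric fusion category in characteristic 29

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjectural classification of semisimple symmetric tensor categories of moderate growth, proposed by Ostrik and published by Coulembier, Etingof and Ostrik. The counterexample is the semisimplification of the category of tilting modules for $E_8$ in characteristic 29. More generally, we describe this semisimplification for every exceptional group and every prime below the Coxeter number that does not divide the order of the Weyl group. We also determine it for all symplectic groups in all characteristics.

## 1. Introduction

Let $k$ be algebraically closed of characteristic $p>0$. Let $G$ be a simple simply connected group with Lie algebra $\mathfrak g$, weight lattice $X$, Weyl group $W$ and Coxeter number $h$. An indecomposable tilting module is *negligible* if $p$ divides its dimension.

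Let $\mathcal C(G)$ be the semisimplification of $\mathrm{Tilt}(G)$ [EO]. It is a semisimple symmetric tensor category whose simple objects are the non-negligible indecomposable tilting modules. Put $\mathrm{Ver}_p=\mathcal C(SL_2)$. Its simple objects $L_1,\dots,L_{p-1}$ are indexed by dimension.

### Previous results

For $p\ge h$, the category $\mathcal C(G)$ is the Verlinde category of Gelfand–Kazhdan and Georgiev–Mathieu [GK, GM]. For $p<h$, the semisimplification was computed for $GL_n$ by Brundan, Entova-Aizenbud, Etingof and Ostrik [BEEO], and for $O_n$ with $p$ odd by Bodish and Tubbenhauer [BT2]. The latter paper leaves the symplectic case open.

For a connected Dynkin diagram $Q$ with Coxeter number less than $p$, let $\mathrm{Ver}_p^+(Q)$ be the Verlinde category of the adjoint group.

**Conjecture** [CEO2, §4.1]. *Every finitely generated semisimple symmetric tensor category of moderate growth is the equivariantization, by a finite group of order prime to $p$, of a Deligne product of a pointed category and categories $\mathrm{Ver}_p^+(Q)$.*

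The conjecture holds for $p=2,3$ [CEO1], and a proof for $p=5$ is announced in [CEO2]. The classification theorem of [CEN] agrees with it. The linearly reductive Lie algebras attached to the categories $\mathrm{Ver}_p^+(Q)$ are described in [EH, §4].

### New results

**Theorem A.** *Let $p=29$. The category $\mathcal C(E_8)$ has exactly 44 simple objects and no proper nontrivial tensor subcategory. The Lie algebra of its Tannakian group in $\mathrm{Ver}_{29}$ is $L_3\oplus L_{15}\oplus L_{27}$. It is not equivalent to any $\mathrm{Ver}_{29}^+(Q)$, and the Conjecture is false.*

Small Lie algebras in $\mathrm{Ver}_p$ are studied in [N]. I have not checked whether this one appears there, and I claim no novelty for its mere existence. The new point is that it is the Lie algebra of a semisimple category.

The first step of the proof is a criterion valid in all types. For odd $p$, fix the primitive $p$-th root of unity $\zeta=-e^{\pi i/p}$. Suppose $p\ge5$ and $p\nmid|W|$. Choose a $W$-invariant integral form on $X$ that is perfect modulo $p$, with $p\nmid(\alpha,\alpha)$ for every root $\alpha$. For $a\in A:=X/pX$ put
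$$t_a(x)=\zeta^{2(a,x)},\qquad R_a^+=\{\alpha>0:\langle a,\alpha^\vee\rangle\equiv0 \bmod p\},\qquad N(a)=|R_a^+|.$$
The $t_a$ are exactly the $p$-torsion points of $\mathrm{Hom}(X,\mathbb C^\times)$. Put $N_0=N(\rho)$, and call $a$ *minimal* if $N(a)=N_0$. The *class* of the indecomposable tilting module $T(\lambda)$ is the $W$-orbit of $\lambda+\rho$ in $A$.

**Theorem B.** *Suppose $p\ge5$ and $p\nmid|W|$, and let $b$ be minimal. An indecomposable tilting module $T$ is negligible if and only if $\mathrm{ch}\,T(t_b)=0$. A class contains a non-negligible module if and only if it is minimal.*

There are fifteen pairs $(G,p)$ with $G$ exceptional, $p<h$ and $p\nmid|W|$. The table assigns to each a distinguished nilpotent element $e$ and its $SL_2$. Let $\Gamma$ be the centralizer of this $SL_2$ in $G(k)$.

The fourth column lists the dimensions of the $SL_2$-summands of $\mathfrak g$ in characteristic zero. The fifth lists the indices $i$ of the summands $L_i$ of the image $\bar{\mathfrak g}$ of $\mathfrak g$ in $\mathrm{Ver}_p$. Exponents denote multiplicities.

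| $e$ | $p$ | $N_0$ | $\mathfrak g$ | $\bar{\mathfrak g}$ | $\Gamma/Z(G)$ |
|---|---|---|---|---|---|
| $G_2(a_1)$ | 5 | 1 | $5,3^3$ | $3^3$ | $S_3$ |
| $F_4(a_3)$ | 5 | 4 | $7^2,5^4,3^6$ | $3^4$ | $S_4$ |
| $F_4(a_2)$ | 7 | 2 | $11^2,9,7,5,3^3$ | $3$ | $S_2$ |
| $F_4(a_1)$ | 11 | 1 | $15,11^2,7,5,3$ | $5,3$ | $S_2$ |
| $E_6(a_3)$ | 7 | 3 | $11^2,9^2,7^2,5^3,3^3$ | $5,3$ | $S_2$ |
| $E_6(a_1)$ | 11 | 1 | $17,15,11^2,9,7,5,3$ | $9,3$ | 1 |
| $E_7(a_3)$ | 11 | 3 | $19,17,15^2,11^3,9,7^2,5,3^2$ | $9,3$ | $S_2$ |
| $E_7(a_2)$ | 13 | 2 | $23,19,17,15^2,11^2,9,7,3^2$ | $3$ | 1 |
| $E_7(a_1)$ | 17 | 1 | $27,23,19,17,15,11^2,7,3$ | $11,3$ | 1 |
| $E_8(a_6)$ | 11 | 8 | $19^2,17,15^3,13^3,11^3,9^3,7^5,5,3^3$ | $7^2,3$ | $S_3$ |
| $E_8(a_5)$ | 13 | 6 | $23^2,21,19,17,15^3,13^2,11^4,9,7,5,3^3$ | $11,3$ | $S_2$ |
| $E_8(a_4)$ | 17 | 4 | $29,27,23^2,19^2,17,15^3,11^2,9,7,5,3$ | $15,9,3$ | $S_2$ |
| $E_8(a_3)$ | 19 | 3 | $35,29,27^2,23,19^2,17,15,11^2,9,3^2$ | $17,3$ | $S_2$ |
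| $E_8(a_2)$ | 23 | 2 | $39,35,29,27,23^2,19,17,15,11,7,3$ | $15,3$ | 1 |
| $E_8(a_1)$ | 29 | 1 | $47,39,35,29,27,23,19,15,11,3$ | $27,15,3$ | 1 |

The fourth and sixth columns are standard data, obtained from [Ca, §13.1]. They apply in good characteristic to the associated cocharacter and the component group [J2, M].

**Theorem C.** *In these fifteen cases, $\mathcal C(G)$ is a fusion category. Restriction to the indicated $SL_2$ induces its fibre functor to $\mathrm{Ver}_p$. Its Tannakian group $\Pi$ is finite, with $\mathrm{Lie}\,\Pi=\bar{\mathfrak g}$ and $\Pi(k)=\Gamma$.*

**Theorem D.** *Let $p$ be any prime, and write $n=\sum n_ip^i$ with $0\le n_i<p$. Then*
$$\mathcal C(Sp_{2n})\simeq\boxtimes_i\,\mathcal C(Sp_{2n_i})$$
*as symmetric tensor categories.*

We do not treat exceptional groups at primes dividing $|W|$. For spin groups we obtain only Theorem B.

### Method

Bodish and Tubbenhauer [BT1], following [AR], prove a double centralizer theorem by using tilting modules in place of semisimplicity. Their key step is that a generalized Schur algebra has a Weyl filtration and therefore acts faithfully on a full tilting module.

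In §4.4 we use the dual form of this argument to prove a centralizer theorem after semisimplification, namely $\Pi(k)=\Gamma$. This gives the simplicity and the rank in Theorem A. Theorem D uses their symplectic Howe duality directly. The additional ingredient, used for Theorem B, is the finite Fourier transform on $A$.

## 2. Standard tools

We use the following facts from [J1, II.4, II.6, II.E].

- Tensor products preserve tilting modules and good filtrations. The quotient of a module with a good filtration by a submodule with a good filtration also has one.
- A module has a good filtration exactly when all higher Ext groups from Weyl modules to it vanish. In particular, taking invariants is exact on such modules.
- Suppose a finite-dimensional module has a good filtration with highest weights in a saturated set $\pi$. Then it is a quotient of a tilting module with highest weights in $\pi$, with kernel having a good filtration. We call this a *tilting cover*.
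- All Weyl factors of an indecomposable tilting module lie in one class (the linkage principle).

Until §6 assume $p\ge5$. For $Y=\bigoplus m_iL_i$ put
$$[Y]=\sum_i m_i\frac{\zeta^i-\zeta^{-i}}{\zeta-\zeta^{-1}}.$$
If $Y$ is the image of a tilting $SL_2$-module $M$, then $[Y]=\mathrm{ch}\,M(\zeta)$. We have
$$[L_i]=(-1)^{i-1}\mathrm{FPdim}\,L_i,\qquad \mathrm{FPdim}\,L_i=\mathrm{FPdim}\,L_{p-i}.$$
The numbers $[L_i]$ with $i$ odd are linearly independent over $\mathbb Q$. By [EOV],
$$S^dL_i=0\quad\text{for } i\ge2 \text{ and } d>p-i.\tag{1}$$

By [CEO1, Theorem 1.1 and §8], a semisimple symmetric tensor category of moderate growth has a fibre functor $F$ to $\mathrm{Ver}_p$, unique up to isomorphism. Moreover,
$$\lim_{n\to\infty}\mathrm{length}(Y^{\otimes n})^{1/n}=\mathrm{FPdim}\,F(Y).\tag{2}$$
This applies to $\mathcal C(G)$.

The Tannakian group $\Pi=\underline{\mathrm{Aut}}^\otimes F$ has coordinate algebra $\bigoplus_S F(S)^*\otimes F(S)$, summed over the simple objects. The category consists of the representations of $\Pi$ compatible with the canonical action of the fundamental group of $\mathrm{Ver}_p$. The object $\mathrm{Lie}\,\Pi$ represents natural transformations $Y\otimes F(-)\to F(-)$ satisfying the Leibniz rule.

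## 3. Proof of Theorem B

For $x\in X$ put $J_x=\sum_w\mathrm{sgn}(w)e^{wx}$ and $\chi(x)=J_x/J_\rho$. Then
$$\mathcal K:=\mathbb C[X]^W=\bigoplus_{a\in A/W}\mathcal K_a,\qquad\mathcal K_a=\mathrm{span}\{\chi(x):x\in a+pX\}.$$
Let $\mathcal N\subset\mathcal K$ be the span of the characters of negligible modules. It is an ideal. By linkage, it is the sum of its intersections with the $\mathcal K_a$.

### Step 1. Non-minimal classes are negligible

The specialization $e^\nu\mapsto q^{2(\rho,\nu)}$ sends $\chi(x)$ to the integral Laurent polynomial
$$\prod_{\alpha>0}\frac{q^{(x,\alpha)}-q^{-(x,\alpha)}}{q^{(\rho,\alpha)}-q^{-(\rho,\alpha)}}.$$
For regular $x$, its order of vanishing at $\zeta$ is $N(x)-N_0$. Hence $N(a)\ge N_0$ for all $a$, and evaluation at $t_\rho$ is nonzero on every minimal $\mathcal K_a$.

An integral Laurent polynomial vanishing at $\zeta$ has value divisible by $p$ at $1$. So $\mathcal K_a\subset\mathcal N$ whenever $a$ is not minimal.

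### Step 2. The fibre functor gives a $p$-torsion point

The ring homomorphism $\mathrm{ch}\,T\mapsto[F(T)]$ on $\mathbb Z[X]^W$ is evaluation at some $t\in\mathrm{Hom}(X,\mathbb C^\times)$. It kills $\mathcal N$. We show that $t^p=1$.

We use the second Adams operation, as in [EOV]. The functor $F$ commutes with $S^2$ and $\Lambda^2$. Lifting $Y\in\mathrm{Ver}_p$ to a tilting $SL_2$-module shows that
$$[S^2Y]-[\Lambda^2Y]=\sigma[Y],$$
where $\sigma$ is the Galois automorphism $\zeta\mapsto\zeta^2$. Therefore $f(t^2)=\sigma(f(t))$ for all $f\in\mathbb Z[X]^W$. Iterating gives $t^{2^{p-1}}\in Wt$, so $t$ has finite order.

Since $F$ preserves dimensions in $k$, we have $f(t)\equiv f(1)$ modulo $1-\zeta$. Orbit sums separate $W$-orbits in every characteristic. Thus $t$ reduces to $1$ modulo a prime above $p$, and its order divides some $p^r$ with $r\ge1$.

The $p$-group $\mathrm{Gal}(\mathbb Q(\mu_{p^r})/\mathbb Q(\zeta))$ preserves the orbit $Wt$, whose size is prime to $p$. It therefore has a fixed point, and this point takes values in $\mu_p$. Hence $t=t_{b_0}$ for some $b_0\in A$.

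### Step 3. Fourier invariance

Let $P_d$ be the space of functions $\varphi$ from $A$ to polynomials of degree at most $d$ on $X\otimes\mathbb C$ such that
$$\varphi(wa)(wv)=\mathrm{sgn}(w)\,\varphi(a)(v).$$
Each $\varphi$ defines a functional on $\mathcal K$ by $\ell_\varphi(\chi(x))=\varphi(x\bmod p)(x)$. Since $a+pX$ is Zariski dense, $\ell_\varphi$ kills $\mathcal K_a$ exactly when $\varphi(a)=0$.

The reflections in the roots of $R_a^+$ fix $a$. So $\varphi(a)$ is divisible by
$$D_a=\prod_{\alpha\in R_a^+}\alpha^\vee.$$

Put $M_d=\{\varphi\in P_d:\ell_\varphi(\mathcal N)=0\}$. Let $\bar M_d$ be the space of degree $d$ parts of its elements. We claim that $\bar M_d$ is stable under
$$\widehat\varphi(a)=\sum_{c\in A}\zeta^{2(a,c)}\varphi(c).$$

By linkage, $M_d$ is stable under multiplication by $W$-invariant functions on $A$.

Next let $m=\sum m_\nu e^\nu\in\mathcal K$. Since $m\chi(x)=\sum m_\nu\chi(x+\nu)$ and $\mathcal N$ is an ideal, $M_d$ is stable under
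$$\varphi\mapsto\varphi',\qquad\varphi'(a)(v)=\sum_\nu m_\nu\,\varphi(a+\nu)(v+\nu).$$
Every invariant function on $A$ is the pushforward of a finitely supported invariant function on $X$. Thus $\bar M_d$ is also stable under convolution with invariant functions.

For the invariant Gaussian $u(a)=\zeta^{(a,a)}$ we have the identity, familiar from the Weil representation,
$$\widehat\varphi=u\cdot\bigl(u^{-1}*(u\varphi)\bigr).$$
This proves the claim. As $\bar M_d$ is finite-dimensional, it is also stable under the inverse transform.

For $b\in A$ define a homogeneous element of $P_{N(b)}$, supported on $Wb$, by
$$\delta_b(a)=\sum_{w:\,wa=b}\mathrm{sgn}(w)\,D_b\circ w.$$
Then
$$\ell_{\widehat{\delta_b}}(f)=c_b\,f(t_b)\quad\text{for a constant }c_b\ne0.\tag{3}$$

To see this, let $\partial$ be the differential operator $e^x\mapsto D_b(x)e^x$, which has order $N(b)$. For $f=\chi(x)$, the left side of (3) is $(\partial J_x)(t_b)$. Exactly $N(b)$ factors of the Weyl denominator vanish at $t_b$, so
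$$(\partial J_x)(t_b)=\chi(x)(t_b)\,(\partial J_\rho)(t_b).$$
The last factor is a nonzero multiple of the permanent of the Gram matrix of $R_b^+$. This permanent is the squared norm of $\prod_{\alpha\in R_b^+}\alpha$ in the symmetric algebra, so it is nonzero. This proves (3). In particular $\delta_b\ne0$, and hence $\delta_b(b)\ne0$.

### Step 4. Conclusion

Put $d=N(b_0)$. By Step 2 and (3), $\widehat{\delta_{b_0}}\in\bar M_d$. By Step 3, $\delta_{b_0}\in\bar M_d$. So some functional killing $\mathcal N$ is nonzero on $\mathcal K_{b_0}$. By Step 1, $b_0$ is minimal.

Write $P=P_{N_0}$ and $M=M_{N_0}$. Divisibility by $D_a$ shows that $P$ has a basis consisting of the $\delta_a$, one for each minimal orbit. Thus $M=\bar M_{N_0}$. This space is Fourier invariant. It is spanned by a subset of the basis, because it is stable under multiplication by invariant functions.

Evaluation at $t_{b_0}$ is nonzero on $1\in\mathcal K_\rho$, so $\delta_\rho\in M$. Hence $\widehat{\delta_\rho}\in M$. By (3) and Step 1, this function is nonzero on every minimal orbit. Therefore $M=P$.

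It follows that evaluation at any minimal $t_b$ kills $\mathcal N$, and that no minimal $\mathcal K_a$ lies in $\mathcal N$. Finally, if $T$ is not negligible, then $\mathrm{ch}\,T(t_b)\equiv\dim T\not\equiv0$ modulo $1-\zeta$. ∎

The proof also gives the following.

**Corollary 1.** *The evaluations at minimal $t_b$ span $\{\ell_\varphi:\varphi\in P\}$. On each minimal $\mathcal K_a$ they are all nonzero and proportional to one another.*

## 4. Proof of Theorem C

Let $(G,p)$ be in the table. Let $V$ be the Weyl module of dimension $7,26,27,56,248$ for $G=G_2,F_4,E_6,E_7,E_8$ respectively. Both $V$ and $\mathfrak g$ are simple and tilting, and $p\nmid\dim V$.

### 4.1. The Lie algebra

In this subsection long roots have squared length 2, and we use Bourbaki's numbering. The trace form of $V$ is respectively $2,6,6,12,60$ times the normalized form, so it is nondegenerate. Hence
$$V\otimes V^*=k\oplus\mathfrak g\oplus U.$$
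The Casimir operator acts on the Weyl module $\Delta(\lambda)$ by $(\lambda,\lambda+2\rho)$. For $U$ the values are:

| $G$ | dimensions of the Weyl factors of $U$ | Casimir values |
|---|---|---|
| $G_2$ | 7, 27 | 4, 28/3 |
| $F_4$ | 26, 273, 324 | 12, 24, 26 |
| $E_6$ | 650 | 36 |
| $E_7$ | 1463, 1539 | 60, 56 |
| $E_8$ | 3875, 27000, 30380 | 96, 124, 120 |

So the Casimir operator is invertible on $U$ for all our primes.

**Lemma 2.** *The modules $V$ and $V^*$ generate $\mathrm{Tilt}(G)$ under tensor products, sums and summands.*

*Proof* (compare [JMW]). It suffices to produce a module of each fundamental highest weight. We have $\mathfrak g$, and we may take exterior powers of degree less than $p$.

For $G_2$ use $V$ and $\mathfrak g$. For $F_4$ add their exterior squares. For $E_6$ use $V,\Lambda^2V,\Lambda^3V$, their duals, and $\mathfrak g$.

For $E_7$, the modules $\Lambda^jV$ with $j\le4$, $\mathfrak g$ and $\Lambda^2\mathfrak g$ give all fundamental weights except $\varpi_2$. The Weyl factors of $V\otimes\mathfrak g$ have Casimir values $133/2,105/2,57/2$. The middle value belongs to $\Delta(\varpi_2)$, which therefore splits off for $p\ge11$.

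For $E_8$, the modules $\Lambda^j\mathfrak g$ with $j\le5$ give $\varpi_8,\dots,\varpi_4$. The values on $S^2\mathfrak g$ are $124,96,0$, so $\Delta(\varpi_1)$, with value 96, splits off. Its exterior square gives $\varpi_3$. The values on $\Delta(\varpi_1)\otimes\mathfrak g$ are $160,144,120,96,60$. So $\Delta(\varpi_2)$, with value 144, splits off. ∎

**Lemma 3.** $\mathrm{Lie}\,\Pi=F(\mathfrak g)$.

*Proof.* By Lemma 2, $\mathfrak l=\mathrm{Lie}\,\Pi$ embeds in $F(V\otimes V^*)$. The action maps $\mathfrak g\otimes T\to T$ are natural and satisfy the Leibniz rule, so $F(\mathfrak g)\subset\mathfrak l$.

Naturality gives $[\mathfrak l,F(\mathfrak g)]\subset F(\mathfrak g)$. Thus the projection of $\mathfrak l$ to $F(U)$ is killed by $F(\mathfrak g)$, and hence by the Casimir operator. This projection is therefore zero, and $\mathfrak l\subset\mathbf 1\oplus F(\mathfrak g)$.

It remains to exclude the identity of $F(V)$. By the Leibniz rule, it suffices to find a trivial summand in $V^{\otimes2}$ or $V^{\otimes3}$. Outside type $E_6$, the module $V$ is self-dual. In type $E_6$, the two Casimir values on $S^2V$ differ by 20, so $V^*$ is a summand of $S^2V$. ∎

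### 4.2. The restriction functor

The weights on $\mathfrak g$ of a cocharacter $\gamma$ associated to $e$ are even and at most $2p-2$. Hence $e^{[p]}=0$.

By [S, M], there is a homomorphism $H=SL_2\to G$ with raising operator $e$ and diagonal cocharacter $\gamma$. Its centralizer is $\Gamma=Z_G(e)\cap Z_G(\gamma)$, which is finite because $e$ is distinguished. Also $Z_G(e)=\Gamma\ltimes R$, where conjugation by $\gamma(s)$ contracts $R$ to $1$ as $s\to0$ [J2, §5].

We use Seitz's theorem [S, Theorem 1.1]: in good characteristic and outside type A, an $A_1$-subgroup whose weights on the adjoint module are at most $2p-2$ acts on it as a tilting module.

For $E_8$, this says that $V|_H$ is tilting. In the other cases use the embeddings
$$G_2\subset B_3,\qquad F_4\subset E_6,\qquad E_6\subset E_7,\qquad E_7\subset E_8.$$
The prime is good for the larger group. Its Lie algebra is a direct sum of $\mathfrak g$, $V$, and possibly $V^*$ and $k$.

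For $G_2$ and $F_4$, the nonzero weights of $V$ are roots. In the five $E_6$ and $E_7$ rows, the largest weights of $\gamma$ on $V$ are $8,12,15,17,21$. In every case the weights are at most $2p-2$, so $V|_H$ is tilting.

By Lemma 2, restriction to $H$ preserves tilting modules. It also preserves good filtrations, by induction using $T(\lambda)\twoheadrightarrow\nabla(\lambda)$. We obtain a symmetric monoidal functor
$$\Phi:\mathrm{Tilt}(G)\to\mathrm{Tilt}(H)\to\mathrm{Ver}_p.$$

For $p<m<2p$, the negligible $H$-module $T(m-1)$ has Weyl factors of dimensions $m$ and $2p-m$. So $\bar{\mathfrak g}=\Phi(\mathfrak g)$ is obtained from the fourth column by deleting the entries $p$ and the pairs $m,2p-m$. This gives the fifth column.

Write $\gamma(\zeta)=t_b$. An even weight of absolute value at most $2p-2$ is divisible by $p$ only if it is zero. Hence $\mathrm{rank}\,G+2N(b)$ is the number of entries in the fourth column. In every row this number is $\mathrm{rank}\,G+2N_0$, so $b$ is minimal.

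On an indecomposable tilting module $T$, all weights of $\gamma$ have the same parity. Therefore
$$\mathrm{FPdim}\,\Phi(T)=|\mathrm{ch}\,T(t_b)|.\tag{4}$$
By Theorem B, $\Phi(T)=0$ exactly when $T$ is negligible.

### 4.3. Finiteness and descent

By (4) and Corollary 1, there is a constant $c$ such that every indecomposable $T$ satisfies
$$\mathrm{FPdim}\,\Phi(T)\le c\,|\mathrm{ch}\,T(t_{b_0})|\le c\,\mathrm{FPdim}\,F(T).$$
Sum over the summands of $\mathfrak g^{\otimes n}$ and take $n$-th roots. This gives $\mathrm{FPdim}\,\Phi(\mathfrak g)\le\mathrm{FPdim}\,F(\mathfrak g)$.

Conversely, $\Phi$ is nonzero on non-negligible modules. So the length of $\mathfrak g^{\otimes n}$ in $\mathcal C(G)$ is at most $(\mathrm{FPdim}\,\Phi(\mathfrak g))^n$. By (2), the two dimensions are equal.

The object $\Phi(\mathfrak g)$ contains neither $L_1$ nor $L_{p-1}$. By the linear independence in §2, the same is true of $F(\mathfrak g)$. Lemma 3 now gives $\mathrm{Hom}(\mathbf 1,\mathrm{Lie}\,\Pi)=0$.

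By Lemma 2, the algebra $\mathcal O(\Pi)$ is generated by a finite-length object $\mathbf 1^{m}\oplus Y$, where $Y$ has no trivial summand. By (1), $Y$ generates a nilpotent ideal $I$. The quotient $\mathcal O(\Pi)/I$ represents the underlying ordinary group scheme. That group scheme has finite type and zero Lie algebra, so it is finite. Hence $\mathcal O(\Pi)$ has finite length, and $\mathcal C(G)$ has finitely many simple objects.

Now quotient $\mathrm{Tilt}(G)$ by the morphisms that factor through sums of negligible modules. The functor $\Phi$ factors through this quotient. The quotient has finitely many indecomposables, so its radical is nilpotent.

If $f$ is a negligible morphism, then $f^{\otimes n}$ is a composite of $n$ negligible morphisms, each lying in this radical. So $\Phi(f)^{\otimes n}=0$ for large $n$, which forces $\Phi(f)=0$. Thus $\Phi$ descends to $\mathcal C(G)$, and $\Phi\cong F$ by uniqueness.

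### 4.4. The centralizer theorem

It remains to prove that the natural map $\Gamma\to\Pi(k)$ is bijective.

Let $H$ act on $O=k[G]$ by conjugation. For a tilting module $T$ and $\theta\in\mathrm{End}_kT$, put $f_\theta(g)=\mathrm{tr}(\theta g)$. Call $T$ *full* if the highest weights of its indecomposable summands form a saturated set $\pi$.

The dual $O_\pi\subset O$ of the generalized Schur algebra has a good $G\times G$-filtration, and $O=\bigcup_\pi O_\pi$ [J1, II.4.20, II.A]. The next lemma refines, in dual form, the faithfulness argument of [BT1, §5].

**Lemma 4.** *Let $T$ be full. Then $\theta\mapsto f_\theta$ maps $\mathrm{End}_kT$ onto $O_\pi$ and $\mathrm{End}_HT$ onto $O_\pi^H$. Its kernel $B$ has a good $H$-filtration. The space $B^H$ is spanned by elements*
$$\sum_ja_j\theta b_j\qquad\text{with }\theta\in\mathrm{End}_HT,\quad a_j,b_j\in\mathrm{End}_GT,\quad\sum_jb_ja_j=0.$$

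*Proof.* The module $E=\mathrm{End}_kT$ is a full tilting module for $G\times G$. Its endomorphisms are sums of maps $\theta\mapsto a\theta b$ with $a,b\in\mathrm{End}_GT$, and $f_{a\theta b}=f_{\theta ba}$.

By Frobenius reciprocity, every $G\times G$-map $E\to O$ has the form $\theta\mapsto f_{\theta u}$ with $u\in\mathrm{End}_GT$. So every such map factors through ours. Applying this to a tilting cover of $O_\pi$ proves that $E\to O_\pi$ is surjective.

The same factorization and the long exact sequence give $\mathrm{Ext}^{>0}(E,B)=0$. Induction using $\Delta(\lambda)\hookrightarrow T(\lambda)$ gives the same vanishing for Weyl modules. Hence $B$ has a good $G\times G$-filtration.

Choose a tilting cover $E^m\to B$. Each component has the form $\theta\mapsto\sum a_j\theta b_j$, and it lands in $B$ only if $\sum b_ja_j=0$. Restriction to the diagonal $G$, and then to $H$, preserves good filtrations. So both $E\to O_\pi$ and $E^m\to B$ remain surjective on $H$-invariants. ∎

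**Lemma 5.** *Suppose an $H$-module $B$ has a good filtration. Then every weight zero vector killed by $e$ lies in $B^H+e^{p-1}B$.*

*Proof.* The weight zero part of $\ker e/\mathrm{im}\,e^{p-1}$ is a half-exact functor, being graded Tate cohomology of $k[e]/(e^p)$. The module $B/B^H$ is filtered by modules $\nabla(n)=k[x,y]_n$ with $n>0$. It suffices to show that the functor vanishes on these.

Here $e=x\partial_y$. The weight zero vector $x^jy^j$ is killed by $e$ only if $p\mid j$. In that case it is a nonzero multiple of $e^{p-1}(x^{j-p+1}y^{j+p-1})$. ∎

Let $\alpha\in\Pi(k)$, so that $\alpha$ is a tensor automorphism of $\Phi$. For $\theta\in\mathrm{End}_HT$, with image $\bar\theta$ in $\mathrm{Ver}_p$, define
$$\hat\alpha(f_\theta)=\mathrm{tr}(\alpha_T\bar\theta).$$
Naturality and cyclicity of the trace show that the right side vanishes on the spanning set of $B^H$ in Lemma 4. Any two tilting modules are summands of a common full one. Hence $\hat\alpha:O^H\to k$ is well defined. It is an algebra homomorphism because $f_{\theta\otimes\theta'}=f_\theta f_{\theta'}$.

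*Claim 1: $\hat\alpha$ kills $O^H\cap e^{p-1}O$.*

After enlarging $T$, write such an element as $f_\theta=e^{p-1}f_{\theta'}$, with $\theta\in\mathrm{End}_HT$ and $\theta'$ of weight $-2(p-1)$. By Lemma 5,
$$\theta-e^{p-1}\theta'\in B^H+e^{p-1}B.$$
Lift $\alpha_T$ to $\tilde\alpha\in\mathrm{End}_HT$. The functional $\mathrm{tr}(\tilde\alpha\,\cdot)$ kills $B^H$. It also kills the image of $e$, because it is $H$-invariant. So it kills $\theta$, which proves the claim.

*Claim 2: $\hat\alpha$ kills every $f\in O^H$ that vanishes on $\Gamma$.*

Contraction by $\gamma$ shows that $f$ vanishes on $Z_G(e)$, which is the zero set of the vector field $e$ on $G$. By the Nullstellensatz, $f^m=\sum u_i\,e(v_i)$ for some $m$ and some $u_i,v_i\in O$.

Hochschild's identity for a derivation with $e^p=0$ states that
$$(ev)^p=-e^{p-1}(v^{p-1}\,ev).$$
Since $e$ kills $p$-th powers, $f^{mp}\in e^{p-1}O$. Claim 1 gives $\hat\alpha(f)^{mp}=0$, which proves Claim 2.

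Thus $\hat\alpha$ is a character of a subalgebra of the functions on the finite set $\Gamma$. It is therefore evaluation at some $z\in\Gamma$. This means that $\mathrm{tr}(\alpha_T\bar\theta)=\mathrm{tr}(\bar z\bar\theta)$ for all $T$ and $\theta$. The trace pairing in $\mathrm{Ver}_p$ is nondegenerate, so $\alpha=\bar z$.

Finally, distinct points of $\Gamma$ are distinct closed $H$-orbits in $G$, so $O^H$ separates them. Hence $\Gamma\to\Pi(k)$ is injective. This proves Theorem C. ∎

## 5. Proof of Theorem A

Let $G=E_8$ and $p=29$. By Theorem C, $\Pi(k)=1$ and $\mathrm{Lie}\,\Pi=\bar{\mathfrak g}=L_3\oplus L_{15}\oplus L_{27}$.

**Lemma 6.** *If $\bar{\mathfrak g}$ acts trivially on $\Phi(S)$ for a simple object $S$, then $S=\mathbf 1$.*

*Proof.* Since $\Pi$ is finite and $\Pi(k)=1$, the augmentation ideal $\mathfrak m$ of $\mathcal O(\Pi)$ is nilpotent. Each $\mathfrak m^d/\mathfrak m^{d+1}$ is a quotient of $S^d\bar{\mathfrak g}^*$. Products of $d$ elements of $\bar{\mathfrak g}$ kill $\mathfrak m^{d+1}$ and pair with $\mathfrak m^d/\mathfrak m^{d+1}$ by symmetrization.

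The symmetrization pairing of $S^d\bar{\mathfrak g}$ with $S^d\bar{\mathfrak g}^*$ is perfect. Indeed, it is multiplicative under direct sums, and by (1) each simple summand contributes only in degrees below $p$. So $\bar{\mathfrak g}$ generates $\mathcal O(\Pi)^*$. Hence $\Pi$ acts trivially on $\Phi(S)$, and $S=\mathbf 1$. ∎

**There is no proper nontrivial subcategory.** If $S\ne\mathbf 1$ is simple, the action map $\mathfrak g\to S\otimes S^*$ in $\mathcal C(G)$ is nonzero by Lemma 6. The object $\mathfrak g$ is simple, and it generates $\mathcal C(G)$ by Lemma 2. So $S$ generates $\mathcal C(G)$.

**Each minimal class contains exactly one simple object.** First let $T$ be non-negligible in the class of $\rho$. The minimal evaluations are proportional on $\mathcal K_\rho$ and agree on $1$. So $\mathrm{ch}\,T(t_b)$ is independent of the minimal element $b$.

Replacing $b$ by its nonzero multiples shows that this number is Galois invariant. Thus $[\Phi(T)]$ is rational. All weights of $\gamma$ are even, so $\Phi(T)$ involves only $L_i$ with $i$ odd. By linear independence, $\Phi(T)$ is a multiple of $\mathbf 1$.

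Since $\bar{\mathfrak g}$ has no trivial summand, it acts trivially on $\Phi(T)$. By Lemma 6, $T=k$. Consequently $\tau=\ell_{\delta_\rho}/\ell_{\delta_\rho}(1)$ computes the multiplicity of $k$ as a summand of a tilting module.

Now let $T,T'$ be non-negligible indecomposables in the same class. By Corollary 1, there is a constant $c\ne0$ with $\mathrm{ch}\,T(t_b)=c\,\mathrm{ch}\,T'(t_b)$ for all minimal $b$. As $\tau$ is a linear combination of these evaluations,
$$\tau(T\otimes T'^*)=c\,\tau(T'\otimes T'^*)=c\ne0.$$
Hence $T\cong T'$.

**There are 44 minimal classes.** The $W$-orbits on $A$ correspond to labellings $s_i\in\mathbb Z_{\ge0}$ of the affine Dynkin diagram with $\sum m_is_i=29$. The marks $m_i$ are $1,2,2,3,3,4,4,5,6$, with sum 30. The zero labels give a simple system for the roots that vanish modulo $p$.

Since $N_0=1$, a class is minimal exactly when it has a single zero label. Suppose this label is at a node of mark $m$. Subtracting 1 from the other labels leaves weighted sum $m-1$. The number of possibilities is the coefficient of $x^{m-1}$ in
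$$\frac1{(1-x)(1-x^2)^2(1-x^3)^2(1-x^4)^2(1-x^5)}=1+x+3x^2+5x^3+10x^4+15x^5+\cdots.$$
The total is $1+2\cdot1+2\cdot3+2\cdot5+10+15=44$.

**The Conjecture fails.** Suppose $\mathcal C(G)$ had the conjectured form. The representations of the finite group would form a Tannakian subcategory. Our category is not Tannakian and has no proper nontrivial subcategory. So the finite group is trivial and the Deligne product has only one nontrivial factor. The category is not pointed, so it would be some $\mathrm{Ver}_{29}^+(Q)$.

The Tannakian group of $\mathrm{Ver}_{29}^+(Q)$ has Lie algebra $\bigoplus L_{2m+1}$. Here $m$ runs over the exponents of $Q$ that remain after deleting every 14, and every $m>14$ together with one copy of $28-m$ ([CEO2, Remark 4.2], [EH, §4]). By uniqueness of the fibre functor, the remaining exponents would be $1,7,13$. This is impossible:

- In type A, they form an initial segment of the positive integers.
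- In types B, C and D, they form an initial segment of the odd positive integers, with at most one extra term.
- In types $G_2,F_4,E_6,E_7$, the exponent 5 remains.
- Type $E_8$ is excluded, since its Coxeter number is 30.

This proves Theorem A. ∎

As a check, the same count for $p=23$ gives 22 simple objects. This is the rank of $\mathrm{Ver}_{23}^+(E_7)$, whose Lie algebra is also $L_3\oplus L_{15}$. Similar counts of singular weights occur for exceptional W-algebras [AvE].

## 6. Proof of Theorem D

Let $V=k^{2n}$ and $T_j=T(\varpi_j)$ for $0\le j\le n$, with $T_0=k$. A superscript $(i)$ refers to $Sp_{2n_i}$.

We use symplectic Howe duality. The module $(\Lambda V)^{\otimes m}$ is tilting. Its endomorphism algebra is generated by a commuting action of $Sp_{2m}$, for which $\Lambda^{d_1}V\otimes\dots\otimes\Lambda^{d_m}V$ is the weight space of weight $(d_1-n,\dots,d_m-n)$. We use this for odd $p$ [AR], and for $m=1$ in every characteristic [BT1].

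The multiplicity space of an indecomposable summand is simple over the endomorphism algebra, and hence over $Sp_{2m}$.

For $m=1$, the summands are the $T_j$, and $T_j$ first occurs in degree $j$. Write $\ell_r$ for the character of the simple $SL_2$-module of highest weight $r$. In the split Grothendieck ring we obtain
$$\sum_d(\Lambda^dV)\,x^{d-n}=\sum_jT_j\,\ell_{n-j}(x).\tag{5}$$

Call $j=\sum j_ip^i$ *admissible* if its digits satisfy $j_i\le n_i$ for all $i$. For admissible $j$, Steinberg's tensor product theorem gives
$$\ell_{n-j}(x)=\prod_i\ell_{n_i-j_i}(x^{p^i}).\tag{6}$$
Take dimensions in (5). The left side becomes $(x+2+x^{-1})^n$, which is congruent modulo $p$ to $\prod_i(x^{p^i}+2+x^{-p^i})^{n_i}$. The $\ell_r$ are linearly independent modulo $p$. So (5) for each $n_i$, together with (6), gives
$$\dim T_j\equiv\begin{cases}\prod_i\dim T^{(i)}_{j_i}&\text{if }j\text{ is admissible},\\0&\text{otherwise}.\end{cases}\tag{7}$$
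For $p=2$, every $T_j$ with $j>0$ is therefore negligible, and both sides of Theorem D are $\mathrm{Vec}$. Assume from now on that $p$ is odd.

Let $\tau$ denote the multiplicity of the trivial summand. The multiplicity space of $k$ in $(\Lambda V)^{\otimes m}$ has lowest weight $-n\varpi_m$, so it is $L(n\varpi_m)$. By (5),
$$\sum_{j^1,\dots,j^m}\tau(T_{j^1}\otimes\dots\otimes T_{j^m})\prod_s\ell_{n-j^s}(x_s)=\mathrm{ch}\,L(n\varpi_m)(x_1,\dots,x_m).$$
By Steinberg's theorem, the right side equals $\prod_i\mathrm{ch}\,L(n_i\varpi_m)(x_1^{p^i},\dots,x_m^{p^i})$. Expand each factor by the same identity and use (6). For admissible $j^1,\dots,j^m$, comparing coefficients gives
$$\tau\Bigl(\bigotimes_sT_{j^s}\Bigr)=\prod_i\tau^{(i)}\Bigl(\bigotimes_sT^{(i)}_{j^s_i}\Bigr).\tag{8}$$

We finish with coloured Brauer categories, following the strategy of [BEEO]. Let $\mathcal B$ be the free rigid symmetric category on objects $b_i$, one for each $n_i\ne0$, where $b_i$ has dimension $2n_i$ and a nondegenerate skew form.

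The skew form on $\Lambda^{p^i}V$ induces a map $T_{p^i}\to T_{p^i}^*$ that is nonzero on the highest weight space. This map is therefore an isomorphism. By (7), $\dim T_{p^i}\equiv2n_i$. So there are symmetric monoidal functors
$$\Psi:\mathcal B\to\mathcal C(Sp_{2n}),\quad b_i\mapsto T_{p^i},\qquad\qquad\Psi':\mathcal B\to\boxtimes_i\,\mathcal C(Sp_{2n_i}),\quad b_i\mapsto V^{(i)}.$$

The functor $\Psi'$ is full by the first fundamental theorem of invariant theory [dCP]. Its target is semisimple, so its kernel is exactly the ideal of negligible morphisms. The kernel of $\Psi$ lies in this ideal, because $\Psi$ preserves traces.

By (8), corresponding Hom spaces in the two targets have equal dimensions. Hence $\Psi$ is also full, with the same kernel.

Both images generate their targets under sums and summands. For $\Psi'$, each $T^{(i)}_j$ is a summand of $(V^{(i)})^{\otimes j}$, since $j\le n_i<p$. For $\Psi$, equations (7) and (8) then show that each non-negligible $T_j$ is a summand of $\bigotimes_iT_{p^i}^{\otimes j_i}$.

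Thus both targets are the additive Karoubi envelope of $\mathcal B$ modulo negligible morphisms. ∎

Each factor in Theorem D reduces to the classical range. If $2r<p$, then $\mathcal C(Sp_{2r})$ is a Verlinde category. If $p<2r<2p$, consider the object $k^{2p-2r}\boxtimes(\text{odd line})$ of $\mathcal C(O_{2p-2r})\boxtimes\mathrm{sVec}$. It has a nondegenerate skew form and dimension $2r$. By the orthogonal first fundamental theorem [dCP], the same kernel argument identifies the subcategory it generates with $\mathcal C(Sp_{2r})$.
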